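# Generic simplicity of Lyapunov spectra over partially hyperbolic and positive-entropy systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We strengthen the Poletti–Viana simplicity criterion for cocycles over partially hyperbolic skew-products. The center need not be neutral, the non-resonance and subexponential-decay conditions are removed, and twisting is needed only on a set of positive measure. We also answer their genericity question for fiber-bunched cocycles, in every dimension and every Hölder class $C^\alpha$ with $\alpha<1$. Finally, over any ergodic volume-preserving $C^2$ diffeomorphism of positive entropy, we prove that an open and dense set of *all* $C^\alpha$ cocycles, $\alpha<1$, has simple spectrum.

## 1. Results

Throughout, $\mathbb K=\mathbb R$ or $\mathbb C$, $d\ge2$, $G=GL_d(\mathbb K)$ or $SL_d(\mathbb K)$, and $0<\alpha\le1$. The space $C^\alpha(M,G)$ consists of the $\alpha$-Hölder maps $A$ with $A^{\pm1}$ bounded, and carries the Hölder topology. Over an ergodic system $(M,f,\mu)$, the cocycle $A^n(x)=A(f^{n-1}x)\cdots A(x)$ has Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_d$. Its spectrum is *simple* if they are distinct.

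### 1.1 The setting of Poletti and Viana

Let $X$ be a finite or countable alphabet with $\#X\ge2$. Let $\sigma$ be the shift on $\Sigma=X^{\mathbb Z}$, with metric $\sum_i2^{-|i|}1_{x_i\ne y_i}$. Write $x=(x^-,x^+)$ for the coordinates $i<0$ and $i\ge0$.

Let $K$ be a compact Riemannian manifold, let $M=\Sigma\times K$, and let $f(x,t)=(\sigma x,f_xt)$ be a partially hyperbolic skew-product as in [PV]. We use only the following properties of this homeomorphism.

* The limits $h^s_{x,y}=\lim (f_y^n)^{-1}f_x^n$, for $x^+=y^+$, and $h^u_{x,y}=\lim (f_y^{-n})^{-1}f_x^{-n}$, for $x^-=y^-$, are homeomorphisms of $K$ depending continuously on $(x,y)$.
* For some $\chi>0$, the $f^n$-image of each local strong stable set $\{(y,h^s_{x,y}t):y^+=x^+\}$ has diameter at most $Ce^{-\chi n}$. The same holds for local strong unstable sets and $f^{-n}$.

As in [PV], $\mu$ is ergodic with *partial product structure*: $\mu=\varrho\cdot(\mu^-\times\mu^+\times\mu^c)$. Here $\mu^\pm$ are fully supported probabilities on the one-sided sequence spaces, $\mu^c$ is a probability on $K$, and $\varrho$ is continuous and bounded away from $0$ and $\infty$. Let $\nu$ be the projection of $\mu$ to $\Sigma$, and let $\mu_x$ be the normalization of $\varrho(x,\cdot)\mu^c$.

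A continuous cocycle $A$ with $\log\|A^{\pm1}\|\in L^1(\mu)$ *has holonomies* if there are continuous families of linear maps $H^s,H^u$, indexed by pairs of points in a local strong stable or unstable set, that obey the composition law, commute with the cocycle, and tend uniformly to $I$ as the two points approach each other. We then have bundle maps of $K\times\mathbb K^d$:
$$F_x(t,v)=(f_xt,A(x,t)v),\qquad \mathcal H^{*}_{x,y}(t,v)=\big(h^*_{x,y}t,\;H^*_{(x,t),(y,h^*_{x,y}t)}v\big),\quad *=s,u.$$
By equivariance, $\mathcal H^s$ and $\mathcal H^u$ extend to global stable and unstable sets.

A cocycle $A\in C^\alpha(M,G)$ is *fiber-bunched* if $\|A^n\|\|(A^n)^{-1}\|\le C\theta^ne^{\alpha\chi n}$ everywhere, for some $\theta<1$ and all $n\ge0$. This is an open condition. Such cocycles have holonomies, given by the usual limits. These limits converge exponentially, with constants that are uniform near $A$ [BGV, ASV].

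Let $p\in\Sigma$ have period $q$, and let $z$ differ from $p$ in finitely many coordinates. Write the homoclinic loop as
$$\Psi=\mathcal H^s_{z,p}\mathcal H^u_{p,z}:(t,v)\mapsto(h(t),\psi(t)v).$$
Both $f_p^q$ and $h$ preserve $\mu_p$ (Lemma 8). Call $t$ *simple* if it is an Oseledets regular point of $F_p^q$ with $d$ distinct exponents. When $t$ and $h(t)$ are simple, the minors of $\psi(t)$ are taken in the Oseledets bases at these two points.

### 1.2 Previous results

The main theorem of [PV] gives simplicity and continuity of the exponents under three hypotheses:

1. The center is *mostly neutral*: $\sup_{x,n}\|Df_x^n\|<\infty$.
2. All exterior powers of $F_p^q$ have simple spectrum almost everywhere.
3. All minors of the loop are non-zero almost everywhere, and they decay subexponentially along orbits.

Poletti and Viana ask whether simplicity is open and dense in their setting. To my knowledge, the best results on genericity are the following.

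* **Partially hyperbolic bases.** For fiber-bunched cocycles, generically $\lambda_1>\lambda_d$ over conservative, accessible, center-bunched diffeomorphisms [ASV]. Poletti [P] obtained this for symplectic cocycles without accessibility. Bezerra and Poletti [BP] proved generic simplicity for random products of quasi-periodic cocycles, assuming for $d>2$ that one factor is diagonal. Twisting on a set of positive measure was known to suffice for $d=2$ [OP, BP].
* **Hyperbolic bases, with holonomies.** Simplicity criteria, and genericity under fiber bunching, are known for measures with product structure [BV, AV1, BPVL, MOP]. Bader and Furman [BF] give a criterion for Zariski dense representations over systems with asymptotically independent past and future.
* **Without fiber bunching.** For hyperbolic measures with product structure, Viana [V] proved that $\lambda_1>\lambda_d$ on an open and dense set; see also [B+]. He conjectured the same for simplicity.

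### 1.3 New results

Theorems A and B concern the setting of §1.1. Neither assumes that the center is mostly neutral.

**Theorem A.** *Let $A$ have holonomies and let $1\le l<d$. Suppose that, for a set of $t$ of positive $\mu_p$-measure, $t$ and $h(t)$ are simple and all $l\times l$ minors of $\psi(t)$ are non-zero. Then $\lambda_l>\lambda_{l+1}$.*

*Moreover, $\lambda_1+\dots+\lambda_l$ is continuous along every sequence $A_j\to A$ in $C^\alpha(M,G)$ whose holonomies converge locally uniformly to those of $A$. In particular, it is continuous at $A$ if $A$ is fiber-bunched.*

Hypotheses 2 and 3 imply these assumptions for all $l$. (The loop in [PV] is $\Psi^{-1}$, but a matrix has all minors non-zero exactly when its inverse does. The continuity proof in [PV] also relies on convergence of holonomies.)

For an example, take $X=\{0,1\}$, $K=\mathbb T^2$, $f_x=\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$, and Bernoulli measure times Lebesgue measure. Let $A=\operatorname{diag}(8,4,2,1)$ when $x_0=0$. When $x_0=1$, let $A$ be a Hölder function of $t$ that equals $I$ outside a small disk and has all minors non-zero at one point. Theorem A gives simplicity, although hypotheses 1–3 all fail for the loop $\dots010\dots$.

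**Theorem B.**

1. *If $2^\alpha<\#X$, an open and dense subset of the fiber-bunched cocycles in $C^\alpha(M,G)$ consists of continuity points of the exponents with simple spectrum.*
2. *If $X$ is finite and $\alpha\log2<h_\nu(\sigma)$, the spectrum is simple on an open and dense subset of the whole space $C^\alpha(M,G)$.*

Part 1 answers the question of [PV] except in the case $\alpha=1$, $\#X=2$.

**Theorem C.** *Let $f$ be a $C^2$ diffeomorphism of a closed manifold $M$, and let $\mu$ be ergodic with entropy $h_\mu>0$. Let $\chi_+$ and $-\chi_-$ be the largest and smallest exponents of $Df$. If*
$$2\alpha<h_\mu\,(1/\chi_++1/\chi_-),$$
*then the spectrum is simple on an open and dense subset of $C^\alpha(M,G)$. If $\mu$ is a volume, this holds for every $\alpha<1$.*

Theorem C applies to every ergodic volume-preserving $C^2$ partially hyperbolic diffeomorphism. It assumes no fiber bunching, accessibility, product structure or hyperbolicity of $\mu$. In the stated range of $\alpha$, it gives the open and dense simplicity conjectured in [V]. I do not prove that conjecture in higher regularity.

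The proofs start from one observation. If $\lambda_l=\lambda_{l+1}$, then a measure invariant under unstable holonomies and a measure invariant under stable holonomies can be coupled on pairs of *orthogonal* $l$-vectors. Theorem A follows by transporting this coupling to the periodic fiber. For Theorems B and C we exclude it by an open finite-time condition, which we achieve by random perturbation.

## 2. Orthogonal pairs and the invariance principle

Let $f$ be a homeomorphism of a Polish metric space $M$ preserving a probability $\mu$. Closed balls are denoted $\mathbb B(x,r)$.

An *unstable partition* is a measurable partition $\xi$ such that, on an invariant conull set,
$$f^{-1}(\xi(x))\subset\xi(f^{-1}x),\qquad \operatorname{diam}f^{-j}(\xi(x))\le R(x)e^{-\chi j}\quad(j\ge0),$$
with $\chi>0$ and $R$ finite and measurable. It has *positive dimension* if its conditional measures satisfy
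$$\liminf_{r\to0}\frac{\log\mu^\xi_x(\mathbb B(x,r))}{\log r}>0\quad\text{for a.e. }x.$$
A *stable partition* is an unstable partition for $f^{-1}$. We also use the recurrence condition
$$\lim_{n\to\infty}\mu\{x:\operatorname{dist}(f^jx,x)\le n^{-1/D}\text{ for some }0<|j|\le n\}=0.\tag{R$_D$}$$

**Theorem D.** *Let $M$ be a compact doubling metric space and let $\mu$ be ergodic. Suppose that there are stable and unstable partitions of positive dimension, and that $(\mathrm R_D)$ holds for some $D>2\alpha$. Then the spectrum is simple on an open and dense subset of $C^\alpha(M,G)$.*

### Notation

Fix $1\le l<d$, and put
$$V=\Lambda^l\mathbb K^d,\qquad B=\Lambda^lA,\qquad L=L(A)=\lambda_1+\dots+\lambda_l.$$
The adjoint $B^\dagger(x)=B(f^{-1}x)^*$ is a cocycle over $f^{-1}$, and $(B^\dagger)^n(f^nx)=B^n(x)^*$. Both cocycles have top exponent $L$. Let $E$ and $E^\dagger$ be their top Oseledets bundles.

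Write $s_1(P)\ge s_2(P)\ge\cdots$ for singular values, and $\kappa(P)=\|P\|\|P^{-1}\|$. The distance between two lines is the least distance between unit representatives. Thus
$$\operatorname{dist}([u],[u'])\le2\|u-u'\|/\|u\|,\tag{1}$$
and $P$ acts projectively with Lipschitz constant at most $2\kappa(P)$. We use the same letter for a vector and its line.

Let $\mathcal D\subset\mathbb PV$ be the compact set of decomposable lines, and let
$$\mathcal O=\{(v,w)\in\mathcal D^2:\langle v,w\rangle=0\}.$$
An *orthogonal pair over $\mu$* is a probability $\pi$ on $M\times\mathcal O$ that projects to $\mu$ and is invariant under
$$(x,v,w)\mapsto(fx,\;B(x)v,\;(B(x)^*)^{-1}w).$$
Its $(x,v)$-marginal $m$ is invariant for $B$, and its $(x,w)$-marginal $m^\dagger$ is invariant for $B^\dagger$.

**Lemma 1.** *If $\mu$ is ergodic and $\lambda_l=\lambda_{l+1}$, there is an orthogonal pair with marginals carried by $\mathbb PE$ and $\mathbb PE^\dagger$.*

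*Proof.* Let $e_1,\dots,e_d$ be an Oseledets basis of $A$ at $x$, ordered by decreasing exponent. The dual basis $(e_i^*)$ is an Oseledets basis of the adjoint, with the same exponents. Hence
$$e_1\wedge\dots\wedge e_l\in E(x),\qquad e_1^*\wedge\dots\wedge e_{l-1}^*\wedge e_{l+1}^*\in E^\dagger(x),$$
and these two vectors are orthogonal. So $\mathcal O\cap(\mathbb PE(x)\times\mathbb PE^\dagger(x))$ is an invariant measurable family of non-empty compact sets. By the Krylov–Bogolyubov theorem for random compact sets [Ar, §1.6], such a family carries an invariant probability over $\mu$. ∎

The next lemma is a form of the invariance principle of Ledrappier [L] and Avila–Viana [AV2]. We include a proof because our holonomies need not satisfy any integrability condition.

**Lemma 2.** *Let $\mu$ be ergodic and let $\xi$ be an unstable partition. Suppose that, on an invariant conull set, there are measurable linear isomorphisms $H_{x,y}:E(x)\to E(y)$, for $y\in\xi(x)$, with*
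$$H_{y,z}H_{x,y}=H_{x,z},\qquad H_{x,y}B(f^{-1}x)=B(f^{-1}y)H_{f^{-1}x,f^{-1}y}.\tag{2}$$
*Then every invariant probability $m$ on $\mathbb PE$ over $\mu$ satisfies $(H_{x,y})_*m_x=m_y$ for all $x,y$ in a conull set with $y\in\xi(x)$.*

*Proof.* Let $\mathcal A_j$ be the $\sigma$-algebra of $f^{-j}\xi$. These increase to the full $\sigma$-algebra mod $0$, because the atom of $x$ has diameter at most $R(f^jx)e^{-\chi j}$.

Let $r=\dim E$. Select measurably a point in each atom of $\xi$ and a basis of $E$ at that point, and transport the basis by $H$. This gives isomorphisms $T_x:E(x)\to\mathbb K^r$ with $T_yH_{x,y}=T_x$. Put
$$\tilde B(x)=T_{fx}B(x)T_x^{-1},\qquad \tilde m_x=(T_x)_*m_x.$$
By (2), $\tilde B^j$ is $\mathcal A_j$-measurable. Since $B|E$ has a single exponent and $f$ preserves $\mu$, we have $\frac1j\log\kappa(\tilde B^j)\to0$ in probability.

Let $\phi:\mathbb P\mathbb K^r\to[-1,1]$ be $1$-Lipschitz. Fix $i\ge1$, and let $a:M\to[-1,1]$ be $\mathcal A_i$-measurable with $\mathbb E[a\mid\mathcal A_{i-1}]=0$. For fixed $v$,
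$$W_n(x,v)=\sum_{j=0}^{n-1}a(f^jx)\,\phi(\tilde B^j(x)v)$$
is a sum of martingale differences for the filtration $(\mathcal A_{i+j})_j$. Azuma's inequality gives
$$\mu\{|W_n(\cdot,v)|>\varepsilon n\}\le2e^{-\varepsilon^2n/2}.$$

Choose $\theta>0$ with $2r\theta<\varepsilon^2/2$, and take an $e^{-\theta n}$-net in $\mathbb P\mathbb K^r$ with $O(e^{2r\theta n})$ points. With probability tending to $1$, we have $|W_n|\le\varepsilon n$ on the whole net. Replacing $v$ by a nearest net point changes $W_n$ by at most
$$\sum_{j<n}\min\{2,\;2\kappa(\tilde B^j(x))e^{-\theta j}\},$$
whose integral is $o(n)$. As $\varepsilon$ is arbitrary, $\int\sup_v|W_n|\,d\mu=o(n)$.

Put $u(x)=\int\phi\,d\tilde m_x$. By invariance, $n\int au\,d\mu=\int W_n\,d\tilde m=o(n)$, so $\int au\,d\mu=0$. Taking $a=\frac12(\mathbb E[u|\mathcal A_i]-\mathbb E[u|\mathcal A_{i-1}])$ shows that all martingale increments of $u$ vanish. Hence $u$ is $\mathcal A_0$-measurable. Countably many $\phi$ determine a measure, so $x\mapsto\tilde m_x$ is $\mathcal A_0$-measurable. This is the claim. ∎

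## 3. Holonomies without fiber bunching

In Sections 3–6, $M$ is compact and $A\in C^\alpha(M,G)$. We fix an unstable partition $\xi$ and a stable partition, with a common $\chi$. Every definition for $(f,B,\xi)$ is also made for $(f^{-1},B^\dagger)$ with the stable partition.

For $y\in\xi(x)$, put
$$H^k_{x,y}=B^k(f^{-k}y)\,B^{-k}(x).$$
Call a probability $m$ on $M\times\mathbb PV$ over $\mu$ *$(C,\gamma)$-regular* if there are measurable maps $H_{x,y}$, with $(H_{x,y})_*m_x=m_y$ for almost every pair in an atom, such that
$$\operatorname{dist}(H_{x,y}v,H^k_{x,y}v)\le Ce^{-\gamma k}\quad\text{for all }k\ge0$$
with probability at least $9/10$ under $d\mu(x)\,dm_x(v)\,d\mu^\xi_x(y)$.

**Lemma 3.** *Let $\mu$ be ergodic and let $A_0$ be a continuity point of $L$. There are $C,\gamma>0$ and a neighborhood $\mathcal U$ of $A_0$ such that, for every $A\in\mathcal U$, every invariant probability over $\mu$ on $\mathbb PE$ or on $\mathbb PE^\dagger$ is $(C,\gamma)$-regular.*

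*Proof.* Put $\gamma=\alpha\chi/2$. Uniformly for $A$ near $A_0$,
$$\|B(f^{-j}y)-B(f^{-j}x)\|\le CR(x)^\alpha e^{-2\gamma j}\qquad(y\in\xi(x),\ j\ge1).\tag{3}$$
The adjoint satisfies the corresponding estimate and has the same $L$, so it suffices to treat $E$. We use the identity
$$H^{k+1}_{x,y}-H^k_{x,y}=B^k(f^{-k}y)\,\big[B(f^{-k-1}y)-B(f^{-k-1}x)\big]\,B^{-k-1}(x).\tag{4}$$

*Step 1: holonomies exist on $E$, for every $A$.* Let $\tau=\gamma/3$. The function $Q=\sup_{i\ge0}e^{-i(L+\tau)}\|B^i\|$ is finite almost everywhere, and $\log Q\circ f-\log Q$ is bounded. Hence $Q(f^{-k}y)=e^{o(k)}$ almost everywhere. For typical $x,y$, for $v\in E(x)$ and for $0\le i\le k$, we therefore have
$$\|B^i(f^{-k}y)\|\le C(y)e^{iL+2\tau k},\qquad \|B^{-k}(x)v\|\le C(x)e^{-kL+\tau k}\|v\|.$$
With (3) and (4), this gives
$$\|B^{-j}(y)(H^{k+1}_{x,y}-H^k_{x,y})v\|\le C(x,y)e^{-jL-\gamma k}\|v\|\qquad(0\le j\le k).$$
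The case $j=0$ shows that $H_{x,y}v=\lim_kH^k_{x,y}v$ exists. Summing over $k\ge j$ gives
$$\|B^{-j}(y)H_{x,y}v-B^{-j}(x)v\|=O(e^{-j(L+\gamma)}).\tag{5}$$
A non-zero vector has backward exponent at least $-L$, with equality exactly on $E$. So (5) determines $H_{x,y}v$ uniquely and shows that it lies in $E(y)$. Uniqueness implies (2) and $H_{y,x}H_{x,y}=I$. Thus Lemma 2 applies.

*Step 2: uniform estimates.* For an integer $N$, put
$$\varphi(x)=\frac1N\log\|B^N(x)\|,\qquad \omega(x,v)=\frac1N\log\frac{\|B^N(x)v\|}{\|v\|}\le\varphi(x).$$
Choose $N$ so that $\int\varphi\,d\mu-L<\gamma/100$ at $A_0$. Since $L$ is continuous at $A_0$, this inequality persists on a neighborhood $\mathcal U$.

Let $A\in\mathcal U$, and let $m$ be an invariant probability on $\mathbb PE$ over $\mu$. Then $\int\omega\,dm=L$, so $\int(\varphi-\omega)\,dm<\gamma/100$. Write $v_{-i}=B^{-i}(x)v$, and fix $R_0$ with $\mu\{R>R_0\}<1/100$. By the maximal ergodic inequality, there is a set $Y$ with $m(Y)\ge0.98$ on which $R(x)\le R_0$ and
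$$\sum_{i=1}^k\big(\varphi(f^{-i}x)-\omega(f^{-i}x,v_{-i})\big)\le\gamma k\quad\text{for all }k.$$

For $(x,v)\in Y$ and $y\in\xi(x)$ we have, with constants independent of $A$ and $m$,
$$\log\|B^k(f^{-k}y)\|\le\sum_{i=1}^k\varphi(f^{-i}y)+C\le\sum_{i=1}^k\varphi(f^{-i}x)+C'.\tag{6}$$
For the first inequality, cut the product into blocks of length $N$ in each of the $N$ possible ways, and average. The second follows from (3). Telescoping also gives
$$\log(\|v_{-k}\|/\|v\|)\le-\sum_{i=1}^k\omega(f^{-i}x,v_{-i})+C.$$
Hence $\|B^k(f^{-k}y)\|\,\|v_{-k}\|\le Ce^{\gamma k}\|v\|$. By (3) and (4),
$$\|H_{x,y}v-H^k_{x,y}v\|\le Ce^{-\gamma k}\|v\|,\qquad\|H_{x,y}v\|\le C\|v\|.\tag{7}$$

By Lemma 2, $(y,H_{x,y}v)$ also has law $m$. So both it and $(x,v)$ lie in $Y$ with probability at least $0.96$. In that case (7), applied from $y$ to $x$, gives $\|v\|\le C\|H_{x,y}v\|$. Now (1) and (7) give regularity. ∎

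## 4. A finite-time test

In this section and the next, $\mu$ need not be ergodic. Put
$$\rho(P,v)=\frac{\|Pv\|}{\|P\|\|v\|}.$$
This is a $1$-Lipschitz function of the line $v$. For $n,k\ge1$ and $\eta>0$, define
$$\Theta_0=\mu\{x:s_2(B^n(x))\ge\eta^3s_1(B^n(x))\},$$
$$\Theta_u=\int\sup_{v\in\mathbb PV}\mu^\xi_x\{y:\rho(B^n(y),H^k_{x,y}v)\le2\eta\}\,d\mu(x).$$
Let $\Theta_s$ be the analogue of $\Theta_u$ for the adjoint, and let $\Theta(A;n,k,\eta)=\Theta_0+\Theta_u+\Theta_s$.

The function $\Theta$ is upper semicontinuous in $A$. This follows from the reverse Fatou lemma, because the defining inequalities are closed conditions and $\mathbb PV$ is compact.

**Lemma 4.** *If $Ce^{-\gamma k}\le\eta\le1/4$ and $\Theta(A;n,k,\eta)<1/2$, then no orthogonal pair over $\mu$ has both marginals $(C,\gamma)$-regular.*

*Proof.* Suppose $\pi$ is such a pair. Since $(y,H_{x,y}v)$ has law $m$, regularity gives
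$$m\{(y,u):\rho(B^n(y),u)\le\eta\}\le\Theta_u+1/10.$$
The corresponding bound holds for $m^\dagger$.

Sample $(x,v,w)$ from $\pi$, and put $P=B^n(x)$ and $w'=(P^*)^{-1}w$. Then $\langle Pv,w'\rangle=0$, and $(f^nx,w')$ has law $m^\dagger$. Since $\Theta+2/10<1$, with positive probability
$$s_2(P)<\eta^3s_1(P),\qquad\rho(P,v)>\eta,\qquad\rho(P^*,w')>\eta.$$
Normalize $P,v,w'$ to have norm $1$. Write $P=ab^*+P'$ with unit vectors $a,b$ and $\|P'\|<\eta^3$. Both $|\langle v,b\rangle|$ and $|\langle a,w'\rangle|$ exceed $\eta-\eta^3$. Therefore
$$|\langle Pv,w'\rangle|>(\eta-\eta^3)^2-\eta^3>0,$$
a contradiction. ∎

## 5. Random perturbations

Below, $Z,Z_1,Z_2,\dots$ are independent and uniformly distributed in the operator-norm unit ball of $d\times d$ matrices over $\mathbb K$. We take $0<\varepsilon\le1/2$. The constants in Lemmas 5 and 6 depend only on $d$.

Bednarski, DeWitt and Quas [BDQ] showed that noise of size $\varepsilon$ separates singular values at rate $\varepsilon^2$. We need a version that allows arbitrary, unbounded matrices between the noise terms. We prove it by the $L^2$ method going back to Furstenberg; compare [SVW].

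**Lemma 5.** *For arbitrary $C_0,\dots,C_N\in GL_d(\mathbb K)$, the product $P=C_N(I+\varepsilon Z_N)\cdots C_1(I+\varepsilon Z_1)C_0$ satisfies*
$$\mathbb E\big[(s_{l+1}(P)/s_l(P))^2\big]\le Ce^{-c\varepsilon^2N}.$$

*Proof. Step 1: the plane.* On $\mathbb K^2$, let $S_0=I$, and let $S_1,S_2$ be the upper and lower shears with off-diagonal entry $\varepsilon/3$. We claim that
$$\Big\|\frac13\sum_{i=0}^2\phi\circ S_i\Big\|_2\le(1-c\varepsilon^2)\|\phi\|_2\qquad(\phi\in L^2(\mathbb K^2)).\tag{8}$$
Let $\|\phi\|_2=1$. By symmetry, assume that $\Omega=\{|z_1|<|z_2|\}$ carries at least half of the mass of $|\phi|^2$. For $j=\lceil6/\varepsilon\rceil$, the sets $\Omega$, $S_1^j\Omega$, $S_1^{2j}\Omega$ are disjoint, so one of the last two carries at most a quarter. Hence $\|\phi\circ S_1^{j'}-\phi\|_2>1/5$ for $j'=j$ or $2j$. It follows that $\|\phi\circ S_1-\phi\|_2\ge1/(10j)$, and the parallelogram law gives (8).

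*Step 2: an operator on flags.* For a flag $\mathcal F=(\mathcal F_-\subset\mathcal F_+)$ of dimensions $l-1$ and $l+1$, let
$$\Pi_{\mathcal F}=\mathcal F_+\cap\mathcal F_-^\perp\cong\mathcal F_+/\mathcal F_-.$$
An invertible matrix $g$ induces $g_{\mathcal F}:\Pi_{\mathcal F}\to\Pi_{g\mathcal F}$. The map $\bar g_{\mathcal F}=|\det g_{\mathcal F}|^{-1/2}g_{\mathcal F}$ preserves volume. Consider measurable fields $\phi_{\mathcal F}\in L^2(\Pi_{\mathcal F})$, with norm $\sup_{\mathcal F}\|\phi_{\mathcal F}\|_2$. The operators
$$(U_g\phi)_{\mathcal F}=\phi_{g\mathcal F}\circ\bar g_{\mathcal F}$$
are isometries, and $U_{gg'}=U_{g'}U_g$.

Fix $\mathcal F$. Let the $S_i$ act on $\Pi_{\mathcal F}$ in an orthonormal basis, and trivially on its orthogonal complement. They fix $\mathcal F$. Put $g'=I+\varepsilon Z/3$. Right multiplication by $S_i$ preserves Lebesgue measure on matrices, and $\|g'S_i-I\|\le\varepsilon$. So the law of $I+\varepsilon Z$ dominates $3^{-2d^2}$ times the law of $g'S_i$, with $i$ uniform and independent of $g'$.

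Since $(U_{g'S_i}\phi)_{\mathcal F}=(U_{g'}\phi)_{\mathcal F}\circ S_i$, estimate (8) applies to this part of the law. The remaining part does not increase norms. Thus $\|\mathbb EU_{I+\varepsilon Z}\|\le1-c\varepsilon^2$. By independence, $\|\mathbb EU_P\|\le e^{-c\varepsilon^2N}$.

*Step 3: singular values.* Let $\phi_{\mathcal F}$ be the indicator of the unit ball. As $\Pi_{\mathcal F}$ has real dimension at most $4$, we have $\langle(U_P\phi)_{\mathcal F},\phi_{\mathcal F}\rangle\ge c\|\bar P_{\mathcal F}\|^{-4}$. Therefore
$$\mathbb E\|\bar P_{\mathcal F}\|^{-4}\le Ce^{-c\varepsilon^2N}\quad\text{for every }\mathcal F.$$
Let $u_\pm$ be unit multivectors representing $\mathcal F_\pm$. Let $b_\pm$ be the wedge of the first $l\pm1$ right singular vectors of $P$. We have
$$\|P_{\mathcal F}\|\le\frac{\|\Lambda^lP\|}{\|\Lambda^{l-1}Pu_-\|},\qquad|\det P_{\mathcal F}|=\frac{\|\Lambda^{l+1}Pu_+\|}{\|\Lambda^{l-1}Pu_-\|}.$$
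Consequently,
$$\|\bar P_{\mathcal F}\|^{-2}\ge\frac{s_{l+1}(P)}{s_l(P)}\,|\langle u_-,b_-\rangle\langle u_+,b_+\rangle|.$$
Square this and average over $\mathcal F$ with the rotation-invariant probability. The mean of $|\langle u_-,b_-\rangle\langle u_+,b_+\rangle|^2$ is a positive constant independent of $P$. The lemma follows. ∎

**Lemma 6.** *For $P\in GL(V)$, $u\in V\setminus\{0\}$ and $t>0$,*
$$\Pr\{\|P\,\Lambda^l(I+\varepsilon Z)u\|\le t\|P\|\|u\|\}\le Ct^{1/l}/\varepsilon.$$

*Proof.* Take $\|u\|=1$, and let $b$ be a top right singular vector of $P$. The event implies $|\langle\Lambda^l(I+\varepsilon Z)u,b\rangle|\le t$.

As $g$ ranges over all matrices, the operators $\Lambda^lg$ include all matrix units of $\operatorname{End}V$. So $Y\mapsto\langle\Lambda^l(I+Y)u,b\rangle$ is a non-zero polynomial of degree at most $l$. By compactness in $(u,b)$, one of its coefficients has modulus at least $c$. After the substitution $Y=\varepsilon Z$, its real or imaginary part therefore has supremum norm at least $c\varepsilon^l$ on the unit ball.

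Now apply the Remez inequality [BG]: for a non-zero real polynomial $Q$ of degree at most $l$ on a convex body in $\mathbb R^N$, the set $\{|Q|\le t\sup|Q|\}$ has relative volume at most $4Nt^{1/l}$. ∎

**Proposition 7.** *Assume the hypotheses of Theorem D, except ergodicity. Fix $A_0\in C^\alpha(M,G)$ and $\gamma>0$. Put $k_n=\lceil(\log n)^2\rceil$ and $\eta_n=e^{-\gamma k_n/2}$. Then there are $A_n\to A_0$ in $C^\alpha(M,G)$ with $\Theta(A_n;n,k_n,\eta_n)\to0$.*

*Proof.* Write $k=k_n$ and $\eta=\eta_n$. Constants do not depend on $n$.

*Step 1: the perturbation.* Given $\delta>0$, take a maximal $\delta$-separated set $\{a_i\}$ in $M$. Choose $\delta^{-1}$-Lipschitz functions $\phi_i:M\to[0,1]$ that equal $1$ on $\mathbb B(a_i,\delta)$ and vanish outside $\mathbb B(a_i,2\delta)$. Define, with the factors in a fixed order,
$$g_{\delta,\varepsilon}(x)=\prod_i\big(I+\varepsilon\phi_i(x)Z_i\big).$$
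By doubling, boundedly many factors are non-trivial at each point. Hence $\|g_{\delta,\varepsilon}-I\|_{C^\alpha}\le C\varepsilon\delta^{-\alpha}$. To each point $x$ we *assign* one variable $Z_i$ with $x\in\mathbb B(a_i,\delta)$. This variable enters $g_{\delta,\varepsilon}(x)$ through the factor $I+\varepsilon Z_i$, and it has no effect outside $\mathbb B(x,4\delta)$.

Fix $\beta$ with $\alpha/D<\beta<1/2$. We use a coarse scale and a fine scale:
$$\delta=\tfrac14n^{-1/D},\quad\varepsilon=n^{-\beta};\qquad\delta'=e^{-(\log n)^{3/2}},\quad\varepsilon'=(\delta')^2.$$
With independent fields, put $A_n=A_0\,g_{\delta,\varepsilon}\,g_{\delta',\varepsilon'}$. Then $A_n\to A_0$ in $C^\alpha$, uniformly over all outcomes. If $G=SL_d$, we finally divide by the $d$-th root of $\det A_n$ that is close to $1$; scalar factors do not affect $\Theta$. It suffices to prove $\mathbb E\Theta\to0$.

*Step 2: the coarse field makes $\Theta_0$ small.* Call $x$ *solitary* if $\operatorname{dist}(f^jx,x)>4\delta$ for $0<|j|\le n$. By $(\mathrm R_D)$ and Markov's inequality, outside a set of $x$ of measure $o(1)$, at least half of the points $x,\dots,f^{n-1}x$ are solitary.

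For such an $x$, the coarse variables assigned to the solitary points are distinct, and each occurs exactly once in the product $A_n^n(x)$. Condition on all other variables and apply Lemma 5 with $N\ge n/2$. Since $s_2(\Lambda^lP)/s_1(\Lambda^lP)=s_{l+1}(P)/s_l(P)$, we obtain
$$\mathbb E\Theta_0\le o(1)+C\eta^{-6}\exp(-cn^{1-2\beta})\longrightarrow0.$$

*Step 3: the fine field makes $\Theta_u$ small.* We have $\kappa(H^k_{x,y})\le e^{C_1k}$ for all $x,y$ and all outcomes. Fix a net $\mathcal N\subset\mathbb PV$ of mesh $\frac12\eta e^{-C_1k}$, with $\#\mathcal N\le e^{C_2k}$. Fix an integer $J>3lC_2/\gamma$.

Sample $y_0$ from $\mu$, and then sample $y_1,\dots,y_J$ independently from $\mu^\xi_{y_0}$. Jensen's inequality and the choice of the mesh give
$$(\mathbb E\Theta_u)^J\le\Pr\big\{\exists v\in\mathcal N\ \ \forall\,1\le i\le J:\ \rho(B^n(y_i),H^k_{y_0,y_i}v)\le3\eta\big\}.\tag{9}$$
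Here $B=\Lambda^lA_n$, and the probability is over both the points and the noise.

Call the tuple *separated* if
$$\operatorname{dist}(f^jy_{i'},y_i)>4\delta'\quad\text{whenever }i\ge1,\ i'\ge0,\ |j|\le n,\ (i',j)\ne(i,0).$$
This has probability $1-o(1)$. For $i'=i$, use $(\mathrm R_D)$. For $i'\ne i$, let
$$Y_n=\{y:\mu^\xi_y(\mathbb B(y,8\delta'))\le n^{-2}\}.$$
Since $\xi$ has positive dimension and $\delta'$ decays faster than any power of $n$, we have $\mu(Y_n)\to1$. In a typical atom, every ball of radius $4\delta'$ meets $Y_n$ in conditional measure at most $n^{-2}$. Given $y_{i'}$, the point $y_i$ has law $\mu^\xi_{y_{i'}}$. So the pair $(i,i')$ fails with probability at most $\mu(Y_n^c)+(2n+1)n^{-2}=o(1)$.

Fix a separated tuple and $v\in\mathcal N$. Let $Z'_1,\dots,Z'_J$ be the fine variables assigned to $y_1,\dots,y_J$, and condition on all other variables. The matrices $H^k_{y_0,y_i}$ are then fixed, and
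$$A_n^n(y_i)=P_i\,(I+\varepsilon'Z_i')\,Q_i,$$
where $P_i,Q_i$ are fixed and $Q_i$ is close to $I$. The $J$ events in (9) are therefore independent. By Lemma 6, for large $n$ each has probability at most
$$C\eta^{1/l}/\varepsilon'\le e^{-\gamma k/(3l)}.$$
Summing over $\mathcal N$ gives
$$(\mathbb E\Theta_u)^J\le o(1)+e^{C_2k-J\gamma k/(3l)}\longrightarrow0.$$

*Step 4: the adjoint.* Repeat Step 3 with the stable partition. The events now read
$$\rho\big(B^n(f^{-n}y_i)^*,\;B^k(y_i)^*(B^k(y_0)^*)^{-1}v\big)\le3\eta.$$
After the same conditioning, the first argument is fixed. The second has the form $\Lambda^lQ_i^*\,\Lambda^l(I+\varepsilon'Z_i'^*)\,u_i$, with $u_i$ fixed and $Q_i$ fixed and close to $I$. Since $Z^*$ has the same law as $Z$, Lemma 6 gives the same bound. Thus $\mathbb E\Theta_s\to0$. ∎

## 6. Proofs of Theorems D and C

**Proof of Theorem D.** Fix $l$. The function $L=\inf_N\frac1N\int\log\|B^N\|\,d\mu$ is upper semicontinuous on the Baire space $C^\alpha(M,G)$. Its continuity points are therefore dense.

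Let $A_0$ be a continuity point. Take $\mathcal U,C,\gamma$ from Lemma 3 and $A_n$ from Proposition 7. For large $n$, we have $Ce^{-\gamma k_n}\le\eta_n\le1/4$, and $A_n$ belongs to the open set
$$\{A\in\mathcal U:\Theta(A;n,k_n,\eta_n)<1/2\}.$$
If some $A$ in this set had $\lambda_l=\lambda_{l+1}$, Lemmas 1 and 3 would give an orthogonal pair with regular marginals, contradicting Lemma 4.

So the interior of $\{\lambda_l>\lambda_{l+1}\}$ accumulates at every continuity point of $L$, and hence is dense. Intersect over $l=1,\dots,d-1$. ∎

To check $(\mathrm R_D)$ we use the **return time theorem** of Wyner–Ziv and Ornstein–Weiss [Sh, Theorem II.5.1]. It states that, for an ergodic finite-valued process of entropy $h$, the first time $T_j$ at which the initial block of length $j$ reappears satisfies $\frac1j\log T_j\to h$ almost surely. It applies equally to the reversed process.

**Proof of Theorem C.** Ruelle's inequality gives $\chi_\pm>0$.

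Ledrappier and Strelcyn [LS] construct an increasing measurable partition subordinate to the unstable manifolds. By construction, some backward iterate of almost every atom lies in a Pesin local unstable manifold. So it is an unstable partition in our sense, and on each atom the leaf distance and the ambient distance are comparable. By Ledrappier–Young [LY], its conditional measures have pointwise dimension $\delta^u$ with $h_\mu\le\chi_+\delta^u$. It therefore has positive dimension. The same holds for $f^{-1}$.

It remains to prove $(\mathrm R_D)$ for $D<h_\mu(1/\chi_++1/\chi_-)$. Fix a small $\tau>0$. Choose a finite partition $\mathcal P$ with
$$h_\mu(f,\mathcal P)>h_\mu-\tau,\qquad\mu\{x:\mathbb B(x,r)\not\subset\mathcal P(x)\}=O(r).$$
Such a partition is generated by a finite cover by small balls $\mathbb B(a,t)$, with each radius chosen where the monotone function $t\mapsto\mu(\mathbb B(a,t))$ is differentiable.

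Put $r=n^{-1/D}$ and $b_\pm=\lfloor(1-2\tau)\log(1/r)/(\chi_\pm+\tau)\rfloor$. We claim that, for almost every $x$ and all large $n$,
$$f^i\mathbb B(x,r)\subset\mathbb B(f^ix,r^\tau)\qquad(-b_-\le i\le b_+).\tag{10}$$
Choose $N$ so that the continuous function $\varphi=\frac1N\log\|Df^N\|$ has integral less than $\chi_++\tau/3$. As in (6),
$$\log\|Df^i(y)\|\le\sum_{j<i}\varphi(f^jy)+C.$$
If (10) holds at times $0,\dots,i-1$, then uniform continuity and Birkhoff's theorem give $\|Df^i\|\le C(x)e^{i(\chi_++\tau)}$ on $\mathbb B(x,r)$. For $i\le b_+$, the image of the ball then has radius at most $C(x)r^{2\tau}\le r^\tau$. This proves (10) for $i\ge0$ by induction. Negative times are treated in the same way.

Hence, outside a set of measure $o(1)+O(r^\tau\log(1/r))$, the ball $\mathbb B(x,r)$ lies in one atom of $\bigvee_{i=-b_-}^{b_+}f^{-i}\mathcal P$. By the return time theorem, with probability tending to $1$ the first return to this atom, in either time direction, takes longer than $\exp((b_++b_-)(h_\mu-\tau))$. For small $\tau$ and large $n$, this exceeds $r^{-D}=n$. So $(\mathrm R_D)$ holds, and Theorem D applies.

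If $\mu$ is a volume, Pesin's formula for $f$ and $f^{-1}$ gives $h_\mu\ge\chi_\pm$. Then $h_\mu(1/\chi_++1/\chi_-)\ge2$. ∎

## 7. Skew-products: proofs of Theorems A and B

We return to §1.1, so $x,y$ now denote points of $\Sigma$. The local strong unstable and stable sets form unstable and stable partitions.

### 7.1 The fiber measures

Neutrality of the center is not needed for holonomy invariance of the measures $\mu_x$.

**Lemma 8.** *For every $x$, $(f_x)_*\mu_x=\mu_{\sigma x}$. All holonomies $h^s_{x,y}$ and $h^u_{x,y}$ send $\mu_x$ to $\mu_y$.*

*Proof.* The map $x\mapsto\mu_x$ is continuous in total variation. The first identity holds almost everywhere, hence everywhere by continuity and full support.

Suppose $x^+=y^+$ is eventually constant. Then $\sigma^nx$ and $\sigma^ny$ converge to the same point, so
$$\|((f^n_y)^{-1}f^n_x)_*\mu_x-\mu_y\|_{TV}=\|\mu_{\sigma^nx}-\mu_{\sigma^ny}\|_{TV}\to0.$$
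Thus $(h^s_{x,y})_*\mu_x=\mu_y$. Such pairs are dense among all pairs with $x^+=y^+$, and continuity gives the general case. The proof for $h^u$ is the same. ∎

**Lemma 9.** *Let $X'\subset X$ be finite, and let $\nu'$ be an ergodic measure of positive entropy on $(X')^{\mathbb Z}$. Then $\mu'=\int\delta_x\times\mu_x\,d\nu'(x)$ is invariant. Its stable and unstable partitions have positive dimension, and it satisfies $(\mathrm R_D)$ for $D<2h_{\nu'}/\log2$.*

*Proof.* Invariance follows from Lemma 8. Let $\bar x$ have past $x^-$ and a fixed future. By Lemma 8, $x^+$ and $h^u_{x,\bar x}t$ are conditionally independent given $x^-$. So the conditional measures on local strong unstable sets project to $\nu'(\cdot\mid x^-)$. Birkhoff's theorem for $-\log\nu'(x_0\mid x^-)$ gives
$$\nu'([x_0\dots x_{j-1}]\mid x^-)=e^{-jh_{\nu'}+o(j)}.$$
This proves positive dimension. The stable case is symmetric.

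Points at distance at most $r$ have the same symbols for $|i|<\log_2(1/r)$. So the return time theorem gives $(\mathrm R_D)$. ∎

**Proof of Theorem B(2).** The space $M$ is compact and doubling. Apply Lemma 9 with $\nu'=\nu$, and then Theorem D. ∎

### 7.2 $su$-pairs

Bundle maps of $K\times\mathbb K^d$ act on the coordinate $v$ by $l$-th exterior powers, and on $w$ by their inverse adjoints. For a measure over $\Sigma$, square brackets denote its conditionals. Thus $m[x]$ is a probability on $K\times\mathcal D$.

Call $m$ a *$u$-state* if $\mathcal H^u_{x,y}m[x]=m[y]$ for all $x,y$ in a conull set with $x^-=y^-$. Equivalently,
$$\int a(x)\,\phi\big(\mathcal H^u_{x,\bar x}(t,v)\big)\,dm=0\tag{11}$$
for all continuous $\phi$ and all bounded $a$ with $\mathbb E[a\mid x^-]=0$. Define *$s$-states* symmetrically. An *$su$-pair* is an orthogonal pair for which $m$ is a $u$-state and $m^\dagger$ is an $s$-state.

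**Lemma 10.** *If $A$ has holonomies and admits no $su$-pair over $\mu$, then both conclusions of Theorem A hold.*

*Proof.* Unstable holonomies preserve backward exponents, so they preserve $E$. Likewise, stable holonomies preserve $E^\dagger$. By Lemmas 2 and 8, invariant probabilities over $\mu$ on $\mathbb PE$ are $u$-states, and those on $\mathbb PE^\dagger$ are $s$-states. Lemma 1 now gives $\lambda_l>\lambda_{l+1}$. In particular, $E$ and $E^\dagger$ are decomposable lines.

Let $A_j\to A$ as in Theorem A. Choose invariant probabilities $m_j$ over $\mu$ carried by the decomposable lines in the top bundle of $\Lambda^lA_j$. They are $u$-states and form a tight family. Let $m$ be the limit of a subsequence. It is invariant for $B$. It also satisfies (11), as one sees by approximating $a$ in $L^1(\nu)$ by bounded continuous functions. Along the subsequence,
$$L(A_j)\to\int\log(\|Bv\|/\|v\|)\,dm.$$
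So it suffices to show that $m$ is carried by $E$.

Otherwise, let $m'$ be the normalized restriction of $m$ to the complement of $E$. It is invariant, and it projects to $\mu$ by ergodicity. It is a $u$-state because $E$ is holonomy invariant. Every line outside $(E^\dagger)^\perp$ approaches $E$ under forward iteration, so Poincaré recurrence forces $m'$ to be carried by $(E^\dagger)^\perp$. Coupling $m'$ with the Dirac masses at $E^\dagger$ gives an $su$-pair, a contradiction. ∎

Both remaining proofs use the following construction. Let $\pi$ be an $su$-pair over $\mu$. Choose a shift-invariant conull set $\Sigma_0$ on which $\pi[x]$ projects to $\mu_x$, on which $F_x\pi[x]=\pi[\sigma x]$, and on which the holonomy identities for $m[x]$ and $m^\dagger[x]$ hold. By equivariance, these identities hold along global stable and unstable sets within $\Sigma_0$.

Since $\nu$ is equivalent to $\mu^-\times\mu^+$, the identity
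$$\sigma_*(\nu|_{\{x_0=i\}})=\nu|_{\{x_{-1}=i\}}$$
shows that $b\mapsto ib$ sends $\mu^+$ to a measure absolutely continuous with respect to $\mu^+$. There are only countably many finite words. We may therefore fix a past $\mathbf a$ and a future $\mathbf b$ such that inserting any finite word between them gives a point of $\Sigma_0$. For **every** $x\in\Sigma$, define
$$x^N=\mathbf a\,x_{-N}\cdots x_{N-1}\,\mathbf b\in\Sigma_0,$$
with the symbols $x_i$ in their original positions. Then $x^N\to x$.

### 7.3 Proof of Theorem A

By Lemma 10, it suffices to rule out an $su$-pair $\pi$ over $\mu$.

For probabilities on $K\times\mathcal D$, write $\zeta\perp\zeta'$ if they are the $(t,v)$- and $(t,w)$-marginals of a probability on $K\times\mathcal O$. This relation is convex, is closed by compactness, and is preserved by bundle maps. We have $m[x]\perp m^\dagger[x]$ for $x\in\Sigma_0$.

Let $N$ run over the large multiples of $q$. The points $z^N$ and $p^N$ differ only in a fixed finite set of coordinates. Applying the holonomy identities to $m[z^N]\perp m^\dagger[z^N]$ gives
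$$\Psi_N\,m[p^N]\perp m^\dagger[p^N],\qquad\Psi_N=\mathcal H^s_{z^N,p^N}\mathcal H^u_{p^N,z^N}\longrightarrow\Psi.\tag{12}$$

The points $\sigma^qp^N$ and $p^{N+q}$ have the same past. Hence
$$m[p^{N+q}]=\mathcal H^u_{\sigma^qp^N,\,p^{N+q}}\,F^q_{p^N}\,m[p^N],$$
and the bundle map on the right converges uniformly to $F_p^q$. Similarly, $\sigma^{-q}p^N$ and $p^{N+q}$ have the same future. So $m^\dagger[p^{N+q}]$ is the image of $m^\dagger[p^N]$ under a bundle map converging to $(F_p^q)^{-1}$.

Take Cesàro averages of $m[p^N]$ and of $m^\dagger[p^N]$, and pass to limits $\zeta,\zeta^\dagger$ along a common subsequence. Both limits are $F_p^q$-invariant and project to $\mu_p$. By (12),
$$\Psi\zeta\perp\zeta^\dagger.\tag{13}$$

Identify $\mathcal D$ with the Grassmannian of $l$-planes, and apply the Oseledets theorem to the tautological bundle over the invertible system $(K\times\mathcal D,F^q_p,\zeta)$. Almost every plane is spanned by vectors whose exponents as $n\to+\infty$ and as $n\to-\infty$ agree. Such vectors lie in Oseledets spaces of $F_p^q$.

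Therefore, over simple points $t$, the measure $\zeta$ is carried by the wedges $e_I(t)$, $\#I=l$, of Oseledets basis vectors. In the same way, $\zeta^\dagger$ is carried there by the wedges $e_J^*(t)$ of dual basis vectors.

By (13), for almost every $t$ such that $t$ and $h(t)$ are simple, there are $I,J$ with
$$\big\langle\Lambda^l\psi(t)\,e_I(t),\;e^*_J(h(t))\big\rangle=0.$$
This number is an $l\times l$ minor of $\psi(t)$, which contradicts the hypothesis. ∎

### 7.4 Proof of Theorem B(1)

Choose a finite $X'\subset X$ with $\#X'>2^\alpha$. Let $\nu'$ be the uniform Bernoulli measure on $(X')^{\mathbb Z}$, and let $\mu'$ be as in Lemma 9. It is carried by the compact doubling space $M'=(X')^{\mathbb Z}\times K$, and it satisfies $(\mathrm R_D)$ for some $D>2\alpha$.

*Step 1: an $su$-pair $\pi$ over $\mu$ yields an $su$-pair over $\mu'$.* Put
$$\pi_N=\frac1N\sum_{i=0}^{N-1}\int\delta_{\sigma^i(x^{2N})}\times\pi[\sigma^i(x^{2N})]\,d\nu'(x).$$
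The projection of $\pi_N$ to $\Sigma$ agrees with $\nu'$ on the coordinates $[-N,N]$. So the sequence is tight, and any limit $\pi'$ projects to $\mu'$, by continuity of $x\mapsto\mu_x$. Since $\pi_N$ is an average of $N$ successive iterates of one measure, $\pi'$ is invariant. Thus $\pi'$ is an orthogonal pair over $\mu'$.

Let $a$ be bounded, depend on finitely many coordinates, and satisfy $\mathbb E_{\nu'}[a\mid x^-]=0$. For $y\in\Sigma_0$, the number $\int\phi\circ\mathcal H^u_{y,\bar y}\,dm[y]$ depends only on $y^-$. For $y=\sigma^i(x^{2N})$, it therefore depends only on the $x_j$ with $j<i$. Also $a(y)=a(\sigma^ix)$ when $N$ is large.

Hence (11) holds for $\pi_N$ for all large $N$, and so for $\pi'$. Because $\nu'$ is Bernoulli, these functions $a$ are $L^1$-dense among all bounded functions with $\mathbb E_{\nu'}[a\mid x^-]=0$. The first marginal of $\pi'$ is therefore a $u$-state. Symmetrically, the second is an $s$-state.

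*Step 2: generically there is no $su$-pair over $\mu'$.* Let $A_0$ be fiber-bunched. Disintegrating over $K$ shows that the conditional measures of a $u$-state at points of $M'$ are related by the linear holonomies, for almost every pair in an atom. The same is true for $s$-states. The holonomy limits converge exponentially and uniformly near $A_0$. So there are $C,\gamma>0$ and a neighborhood $\mathcal U$ of $A_0$, consisting of fiber-bunched cocycles, on which all $u$-states and $s$-states over $\mu'$ are $(C,\gamma)$-regular.

Proposition 7, applied to $(M',f,\mu')$, gives $A_n'\to A_0|_{M'}$ with $\Theta\to0$. A retraction $X\to X'$ induces a Lipschitz retraction $r:M\to M'$. The extensions
$$A_n=A_0\cdot\big((A_0^{-1}A_n')\circ r\big)$$
converge to $A_0$ in $C^\alpha(M,G)$. For large $n$, the cocycle $A_n$ lies in the open set
$$\{A\in\mathcal U:\Theta(A|_{M'};n,k_n,\eta_n)<1/2\},$$
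where $\Theta$ is computed for $\mu'$.

By Lemma 4, no cocycle in this set has an $su$-pair over $\mu'$. By Step 1, none has an $su$-pair over $\mu$. By Lemma 10, each satisfies $\lambda_l>\lambda_{l+1}$ and is a continuity point of $\lambda_1+\dots+\lambda_l$.

Since $A_0$ was arbitrary, these properties hold on an open and dense set of fiber-bunched cocycles. Intersect these sets over $l=1,\dots,d-1$, and note that $\lambda_1+\dots+\lambda_d=\int\log|\det A|\,d\mu$ is continuous. ∎

## References

[Ar] L. Arnold, *Random Dynamical Systems*, Springer, 1998.

[ASV] A. Avila, J. Santamaria, M. Viana, Holonomy invariance: rough regularity and applications to Lyapunov exponents, *Astérisque* 358 (2013).

[AV1] A. Avila, M. Viana, Simplicity of Lyapunov spectra: a sufficient criterion, *Port. Math.* 64 (2007).

[AV2] A. Avila, M. Viana, Extremal Lyapunov exponents: an invariance principle and applications, *Invent. Math.* 181 (2010).

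[B+] M. Bessa, J. Bochi, M. Cambrainha, C. Matheus, P. Varandas, D. Xu, Positivity of the top Lyapunov exponent for cocycles on semisimple Lie groups over hyperbolic bases, arXiv:1611.10158.

[BDQ] S. Bednarski, J. DeWitt, A. Quas, Effective gaps between singular values of non-stationary matrix products subject to non-degenerate noise, arXiv:2507.04058.

[BF] U. Bader, A. Furman, Lyapunov spectrum via boundary theory I, arXiv:2504.09731.

[BG] Yu. Brudnyi, M. Ganzburg, On an extremal problem for polynomials in $n$ variables, *Math. USSR Izv.* 7 (1973).

[BGV] C. Bonatti, X. Gómez-Mont, M. Viana, Généricité d'exposants de Lyapunov non-nuls pour des produits déterministes de matrices, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 20 (2003).

[BP] J. Bezerra, M. Poletti, Random product of quasi-periodic cocycles, arXiv:1907.00815.

[BPVL] L. Backes, M. Poletti, P. Varandas, Y. Lima, Simplicity of Lyapunov spectrum for linear cocycles over non-uniformly hyperbolic systems, arXiv:1612.05056.

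[BV] C. Bonatti, M. Viana, Lyapunov exponents with multiplicity 1 for deterministic products of matrices, *Ergodic Theory Dynam. Systems* 24 (2004).

[L] F. Ledrappier, Positivity of the exponent for stationary sequences of matrices, in *Lyapunov Exponents*, Lecture Notes in Math. 1186, Springer, 1986.

[LS] F. Ledrappier, J.-M. Strelcyn, A proof of the estimation from below in Pesin's entropy formula, *Ergodic Theory Dynam. Systems* 2 (1982).

[LY] F. Ledrappier, L.-S. Young, The metric entropy of diffeomorphisms I, II, *Ann. of Math.* 122 (1985).

[MOP] K. Marin, D. Obata, M. Poletti, Simple Lyapunov spectrum of partially hyperbolic diffeomorphisms, arXiv:2507.12715.

[OP] D. Obata, M. Poletti, On the genericity of positive exponents of conservative skew products with two-dimensional fibers, arXiv:1809.03874.

[P] M. Poletti, Stably positive Lyapunov exponents for symplectic linear cocycles over partially hyperbolic diffeomorphisms, arXiv:1605.00044.

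[PV] M. Poletti, M. Viana, Simple Lyapunov spectrum for certain linear cocycles over partially hyperbolic maps, *Nonlinearity* 32 (2019); arXiv:1610.05294.

[Sh] P. Shields, *The Ergodic Theory of Discrete Sample Paths*, American Mathematical Society, 1996.

[SVW] C. Shubin, R. Vakilian, T. Wolff, Some harmonic analysis questions suggested by Anderson–Bernoulli models, *Geom. Funct. Anal.* 8 (1998).

[V] M. Viana, Almost all cocycles over any hyperbolic system have nonvanishing Lyapunov exponents, *Ann. of Math.* 167 (2008).
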